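\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Virtual abelianness of fundamental groups\\ via heat kernel embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
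\maketitle

\begin{abstract}
We use the heat kernel embedding of a noncollapsed $\RCD(K,N)$ space into $L^2$ to linearize isometries close to the identity, with constants depending only on curvature, dimension and volume. We deduce that if a complete $n$-manifold has nonnegative Ricci curvature and its universal cover has Euclidean volume growth, then its fundamental group has a normal abelian subgroup whose index is bounded in terms of $n$ and the asymptotic volume ratio. This settles the virtual abelianness part of a conjecture of Pan and Rong in all dimensions. Finitely generated fundamental groups remain virtually abelian when the cover only has volume growth of order $n-\beta$, for a dimensional constant $\beta>0$.
\end{abstract}

\tableofcontents

\section{Introduction}

The fundamental group of a complete manifold with nonnegative sectional curvature contains an abelian subgroup of finite index. Under the assumption $\Ric\ge0$ much less is true. Finitely generated subgroups are virtually nilpotent by Milnor and Gromov \cite{Mi,Gr}, and Kapovitch and Wilking \cite{KW} found a nilpotent subgroup whose index is bounded by the dimension alone. Conversely, Wei \cite{Wei} and Wilking \cite{Wi} realized every finitely generated virtually nilpotent group. Bru\`e, Naber and Semola \cite{BNS} showed that even finite generation may fail.

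In Wei's examples the universal cover collapses at infinity, and one expects a volume condition to restore the behavior seen under sectional curvature bounds. If $M^n$ itself has Euclidean volume growth, then $\pi_1(M)$ is finite \cite{Li,An}. The natural condition that allows infinite groups concerns the universal cover $\widetilde M$:
\begin{equation}\label{eq:evg}
\lim_{R\to\infty}\frac{\vol B_R(\tilde o)}{R^n}\ge v>0 .
\end{equation}
A conjecture going back to Pan and Rong \cite{PR}, see also \cite{Pa18,Pa24}, makes two predictions under \eqref{eq:evg}. The first is that $\pi_1(M)$ is finitely generated. The second is that it contains a normal abelian subgroup of index at most $C(n,v)$. In this paper we prove the second prediction. We do not address the first, and we do not need it.

\subsection*{Earlier work}

Pan obtained the second prediction under additional hypotheses. In \cite{Pa18} he assumes that the cross sections of the asymptotic cones of $\widetilde M$ stay close to one fixed space, which covers the case of almost maximal $v$. In \cite{Pa24}, following \cite{Pa21}, he assumes that the escape rate of $M$ is not $1/2$. This is a condition on how far minimal geodesic loops travel from their base point. H.~Huang and X.-T.~Huang \cite{HH} proved both predictions in dimension four. To our knowledge the second one was open for $n\ge5$, even for finitely generated groups. For results in the opposite regime of slow volume growth, see \cite{NPZ}.

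The arguments of \cite{Pa18,Pa24} study the limit groups acting on asymptotic cones. The obstacle to this approach is that the cones and the orbits in them may keep changing with the scale. We work instead at one large scale, with estimates that are linear in the displacement of an isometry, however small it is.

\subsection*{Embedding into $L^2$ and linearization of isometries}

Let $p_t$ be the heat kernel and let $\Phi_t(x)=p_t(x,\cdot)\in L^2$. B\'erard, Besson and Gallot \cite{BBG} showed that on a closed manifold $\Phi_t$ is, after normalization, almost isometric for small $t$. Ambrosio, Honda, Portegies and Tewodrose \cite{AHPT} extended this, in an integral sense, to compact $\RCD$ spaces. Their idea is to blow up at typical points, where the heat kernel becomes Gaussian and Sobolev functions become linear. A compactness argument then makes the result uniform among noncollapsed spaces.

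We combine this idea with the fact that $\Phi_t$ commutes with isometries. For an isometry $g$ and a unit ball $B$, put
\[
\|g\|=\sup_{x\in B}\dist(gx,x),\qquad L(g)(x,y)=p_t(gx,y)-p_t(x,y)\quad(x,y\in B).
\]
The semigroup property gives the identity
\begin{equation}\label{eq:identity}
\bigl(L(hg)-L(h)-L(g)\bigr)(x,y)
=\bigl\langle\Phi_{t/2}(gx)-\Phi_{t/2}(x),\,\Phi_{t/2}(h^{-1}y)-\Phi_{t/2}(y)\bigr\rangle_{L^2}.
\end{equation}
So $L$ is additive up to a quadratic error, like the logarithm of a Lie group. This is a version of Gleason's convolution argument \cite{Gl,Tao}, with the heat kernel in place of a convolution on the group.

To make use of \eqref{eq:identity} we need $L(g)$ to have size comparable to $\|g\|$. This is not automatic, because $\Phi_t$ degenerates at singular points, see \cite{AHPT,HS}. A blow-up shows only that $\Phi_t$ is nondegenerate on a set of definite measure, and the displacement of $g$ could be much smaller on that set than elsewhere. We exclude this by the estimate
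\begin{equation}\label{eq:slabintro}
\vol\bigl\{y\in B:\ |\dist(x,y)-\dist(x',y)|\le\eta\,\dist(x,x')\bigr\}\le C\eta ,
\end{equation}
which holds uniformly as $\dist(x,x')\to0$ (Theorem~\ref{th:slab}). Its infinitesimal form is elementary. The component of a Killing field along a geodesic is constant. Hence a Killing field that is small on a set $E$ is, at any other point, almost orthogonal to all directions leading to $E$, and volume comparison bounds the measure of these directions from below.

The case $\eta=0$ of \eqref{eq:slabintro} follows from uniqueness of optimal maps \cite{GRS}. Distance functions were used for a related purpose, on Reifenberg subsets of limit spaces, by Colding and Naber \cite{CN}.

\subsection*{Our results}

All results are proved for noncollapsed $\RCD$ spaces. For a complete manifold $M^n$ they read as follows.
\begin{itemize}
\item[(1)] If $\Ric\ge0$ and \eqref{eq:evg} holds, then $\pi_1(M)$ has a normal abelian subgroup of index at most $C(n,v)$ (Theorem~\ref{th:main}).
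\item[(2)] There is $\beta=\beta(n)>0$ such that, if $\Ric\ge0$ and
\[
\limsup_{R\to\infty}\frac{\vol B_R(\tilde o)}{R^{n-\beta}}>0,
\]
then every finitely generated subgroup of $\pi_1(M)$ is virtually abelian (Theorem~\ref{th:gap}). Thus the collapse in Wei's examples has to occur at a definite polynomial rate.
\item[(3)] If $\Ric\ge-(n-1)$ and $\vol B\ge v$, then there are $\eps,C$, depending only on $n$ and $v$, such that
\[
\|[g,h]\|\le C\|g\|\|h\|,\qquad m\|g\|\le C\|g^m\|
\]
whenever $g,g^2,\dots,g^m$ and $h$ have displacement at most $\eps$ (Theorem~\ref{th:gleason}).
\end{itemize}
In the terminology of \cite{Tao}, (3) says that displacement is a Gleason metric with uniform constants. It sharpens the theorem of Cheeger and Colding \cite{CC2} that noncollapsed spaces admit no small groups of isometries. It also rules out small almost subgroups (Corollary~\ref{cor:nsas}), which Pan and Rong \cite{PR} did for actions with their scaling nonvanishing property. Uniform inequalities of Gleason type are known for the escape norms of approximate groups \cite{BGT}. What matters here is that they hold for the displacement itself, which is bounded from below on a discrete group.

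\subsection*{Plan of the paper}

Section~\ref{sec:prel} lists the results that we quote. Section~\ref{sec:slab} proves \eqref{eq:slabintro} and derives the comparison of displacements. Section~\ref{sec:heat} contains the blow-up argument and the proof of (3). Section~\ref{sec:groups} deduces (1) and (2).

\section{Preliminary notions}\label{sec:prel}

\subsection{Noncollapsed spaces}

Fix an integer $N\ge2$. An $\RCD(K,N)$ space $(X,\dist,\meas)$ with full support is \emph{noncollapsed} if $\meas=\mathcal H^N$. Complete Riemannian $N$-manifolds with $\Ric\ge K$ are examples. Such spaces are proper and geodesic. When we rescale the distance, $\meas$ always denotes the Hausdorff measure of the new distance. We write $\cM(N,v)$ for the class of pointed noncollapsed $\RCD(-(N-1),N)$ spaces $(X,o)$ with $\meas(B_1(o))\ge v$.

We use the Bishop--Gromov inequality and the following results of De Philippis and Gigli \cite{DPG}.

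\begin{theorem}\label{th:dpg}
\begin{itemize}
\item[(1)] In a noncollapsed $\RCD(K,N)$ space, $\meas(B_r(x))$ is at most the volume of a ball of radius $r$ in the model space, and almost every point has $\R^N$ as its only tangent cone.
\item[(2)] A noncollapsed $\RCD(0,N)$ space in which all balls centered at one point have Euclidean volume is isometric to $\R^N$.
\item[(3)] Every sequence $(X_j,o_j)$ of pointed noncollapsed $\RCD(K,N)$ spaces has a subsequence with a pointed Gromov--Hausdorff limit $(X,o)$, for which one of the following holds. Either $\meas(B_1(o_j))\to0$ and $X$ has Hausdorff dimension at most $N-1$, or $X$ is a noncollapsed $\RCD(K,N)$ space and the Hausdorff measures converge weakly.
\end{itemize}
\end{theorem}

Put $\dist_x=\dist(x,\cdot)$, so that $|\nabla\dist_x|=1$ almost everywhere. If $K=-(N-1)$, the Laplacian comparison theorem \cite{Gi} and the inequality $\coth r\le 1+1/r$ give
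\begin{equation}\label{eq:lap}
-\int_X\langle\nabla\psi,\nabla\dist_x\rangle\di\meas\le(N-1)\int_X\psi\Bigl(\frac1{\dist_x}+1\Bigr)\di\meas
\end{equation}
for all Lipschitz $\psi\ge0$ with compact support in $X\setminus\{x\}$.

\subsection{Heat kernel and convergence of functions}

On an $\RCD(-(N-1),N)$ space, for $0<t\le1$, every $y$ and almost every $x$,
\begin{equation}\label{eq:gauss}
\sqrt t\,|\nabla_xp_t(x,y)|+t\,|\Delta_xp_t(x,y)|\le\frac{C(N)}{\meas(B_{\sqrt t}(x))}\exp\Bigl(-\frac{\dist(x,y)^2}{5t}\Bigr),
\end{equation}
see \cite{JLZ} and \cite[Subsection 2.2]{AHPT}. The next facts are taken from \cite{AH17,AH18} and \cite[Subsection 2.4]{AHPT}.

\begin{theorem}\label{th:conv}
Consider a sequence $(X_j,o_j)$ of $\RCD(K,N)$ spaces converging in the pointed measured Gromov--Hausdorff sense.
\begin{itemize}
\item[(1)] If $y_j\to y$, then $p_1(\cdot,y_j)$ converges to $p_1(\cdot,y)$ strongly in $H^{1,2}$.
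\item[(2)] Suppose that $f_j(o_j)=0$ and that, for every $R$, on $B_R(o_j)$ the functions $f_j$ are uniformly Lipschitz and $\|\Delta f_j\|_{L^\infty}\to0$. Then a subsequence converges to a harmonic function, locally uniformly and strongly in $H^{1,2}_{\rm loc}$.
\item[(3)] If $f_j\to f$ and $f_j'\to f'$ strongly in $H^{1,2}_{\rm loc}$, with locally uniformly bounded gradients, then $\langle\nabla f_j,\nabla f_j'\rangle\to\langle\nabla f,\nabla f'\rangle$ strongly in $L^2_{\rm loc}$.
\end{itemize}
\end{theorem}

\subsection{Isometries}

An isometry $g$ of a noncollapsed space preserves $\meas$, and therefore $p_t(gx,gy)=p_t(x,y)$. For a pointed space $(X,o)$ we set
\[
\|g\|:=\sup_{x\in B_1(o)}\dist(gx,x).
\]
Then $\|g^{-1}\|=\|g\|$, $\|gh\|\le\|g\|+\|h\|$ and $\|g^{-1}h\|=\sup_{B_1(o)}\dist(gx,hx)$.

A group of isometries is \emph{discrete} if it is so for the compact-open topology. The deck group of a Riemannian covering is discrete. We write $[g,h]=g^{-1}h^{-1}gh$. If $[g,h]$ commutes with $g$ and $h$, then $[g^k,h^j]=[g,h]^{kj}$.

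\section{Almost equidistant points}\label{sec:slab}

In this section $X$ is a noncollapsed $\RCD(-(N-1),N)$ space, and $C$ denotes constants depending only on $N$ and $R$. No lower volume bound is assumed.

\begin{theorem}\label{th:slab}
Let $x,x'\in X$ with $0<d:=\dist(x,x')\le R$. Then for all $\eta>0$
\[
\meas\bigl(\{y\in B_R(x):\ |\dist(x,y)-\dist(x',y)|\le\eta d\}\bigr)\le C\eta .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{th:dpg}(1) we may assume $\eta\le1/4$. We use the analog of confocal coordinates,
\[
w:=\dist_x-\dist_{x'},\qquad\sigma:=\tfrac12(\dist_x+\dist_{x'})\ge d/2 .
\]
Since both distance functions have unit gradient, almost everywhere
\begin{equation}\label{eq:confocal}
\langle\nabla w,\nabla\sigma\rangle=0,\qquad
|\nabla\sigma|^2=1-\tfrac14|\nabla w|^2,\qquad
\langle\nabla w,\nabla\dist_x\rangle=\tfrac12|\nabla w|^2 .
\end{equation}
Let $\varphi:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[-\eta d,\eta d]$ and to $0$ outside $(-2\eta d,2\eta d)$. On the support of $\varphi(w)$ we have $|w|\le d/2\le\sigma$, so both $\dist_x$ and $\dist_{x'}$ lie in $[\sigma/2,3\sigma/2]$.

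\textit{Step 1: $\nabla w$ is small in the mean.} We claim that for $d/2\le s\le2R$
\begin{equation}\label{eq:energy}
\int_{\{s\le\sigma<2s\}}\varphi(w)|\nabla w|^2\di\meas\le C\eta d\,s^{N-1}.
\end{equation}
Let $0\le\zeta\le1$ be a $(4/s)$-Lipschitz function, equal to $1$ on $\{s/2\le\dist_x\le3s\}$ and supported in $\{s/4\le\dist_x\le4s\}$. Then $\zeta=1$ wherever the integrand in \eqref{eq:energy} is nonzero. Put $\Psi(a)=\int_a^\infty\varphi$, so that $0\le\Psi\le4\eta d$. Inequality \eqref{eq:lap} with $\psi=\zeta\Psi(w)$ and the last identity in \eqref{eq:confocal} give
\[
\frac12\int_X\zeta\varphi(w)|\nabla w|^2\di\meas
\le\int_X\Psi(w)\Bigl(|\nabla\zeta|+(N-1)\Bigl(\frac4s+1\Bigr)\zeta\Bigr)\di\meas
\le\frac{C\eta d}{s}\,\meas(B_{5s}(x)).
\]
This proves \eqref{eq:energy}, because $\meas(B_{5s}(x))\le Cs^N$.

\textit{Step 2: volume comparison along $\nabla\sigma$.} On the support of $\varphi(w)$,
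\[
\frac12\Bigl(\frac1{\dist_x}+\frac1{\dist_{x'}}\Bigr)=\frac{\sigma}{\sigma^2-w^2/4}\le\frac1\sigma+\frac{d^2}{\sigma^3}.
\]
Define $H(s):=(N-1)(s^{-1}+d^2s^{-3}+1)$ and
\[
F(s):=\int_s^{2R}\exp\Bigl(\int_s^\tau H\Bigr)\di\tau\quad\text{for }d/2\le s\le2R,\qquad F(s):=0\quad\text{for }s\ge2R .
\]
On $[d/2,2R)$ we have $-F'=1+HF$. We also have $H(s)\le C/s$ and $\exp(\int_s^\tau H)\le C(\tau/s)^{N-1}$ there, because $\int_{d/2}^\infty d^2s^{-3}\di s=2$. Hence $|F'(s)|\le Cs^{-N}$.

The function $\psi=\varphi(w)F(\sigma)$ is Lipschitz, with compact support in $X\setminus\{x,x'\}$. We average the inequalities \eqref{eq:lap} for $x$ and for $x'$. Since $\langle\nabla w,\nabla\sigma\rangle=0$, the derivative of $\varphi$ does not appear, and we get
\[
\int_{\{\sigma<2R\}}\varphi(w)\,(1+HF)(\sigma)\,|\nabla\sigma|^2\di\meas\le\int_{\{\sigma<2R\}}\varphi(w)\,(HF)(\sigma)\di\meas .
\]
Substituting $|\nabla\sigma|^2=1-|\nabla w|^2/4$ yields
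\[
\int_{\{\sigma<2R\}}\varphi(w)\di\meas\le\frac14\int_{\{\sigma<2R\}}\varphi(w)|F'(\sigma)||\nabla w|^2\di\meas .
\]
By \eqref{eq:energy} with $s_j=2^{j-1}d$, the right hand side is at most $C\sum_{j\ge0}\eta d/s_j\le C\eta$. Since $B_R(x)\subset\{\sigma<2R\}$, the theorem follows.
\end{proof}

\begin{corollary}[Comparison of displacements]\label{cor:disp}
Let $E\subset B_R(o)$ be a Borel set of positive measure. Every isometry $g$ of $X$ satisfies
\[
\sup_{x\in B_R(o)}\dist(gx,x)\le\frac{C}{\meas(E)}\,\sup_{y\in E}\dist(gy,y).
\]
\end{corollary}

\begin{proof}
Let $D$ be the supremum on the right. Fix $x\in B_R(o)$, and put $x'=g^{-1}x$ and $d=\dist(x,x')=\dist(gx,x)$. We may assume $d>0$. For $y\in E$,
\[
|\dist(x,y)-\dist(x',y)|=|\dist(x,y)-\dist(x,gy)|\le D .
\]
If $d\le8R$, Theorem~\ref{th:slab} with radius $8R$ and $\eta\downarrow D/d$ gives $\meas(E)\le CD/d$. If $d>8R$, then $D\ge d-4R\ge d/2$, and we conclude because $\meas(E)\le C$.
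\end{proof}

In particular, $\|g\|=0$ only for the identity, and $\|g_j\|\to0$ implies that $g_j$ converges to the identity uniformly on bounded sets. Hence a discrete group $\Gamma$ satisfies
\begin{equation}\label{eq:discrete}
\inf\{\|g\|:\ g\in\Gamma,\ g\ne1\}>0 .
\end{equation}

\section{Linearization of isometries via heat kernels}\label{sec:heat}

\subsection{Nondegeneracy of the embedding via blow-up}

We first find a set of definite measure at whose points the heat kernel embedding does not degenerate. The proof follows the blow-up method of \cite{AHPT}. We add the maximal function argument used for rectifiability in \cite{CC3,BPS}, which lets us control finite differences.

\begin{lemma}\label{lem:blowup}
There is $\delta=\delta(N)\in(0,1)$ with the following property. Let $(Y,o)$ be a noncollapsed $\RCD(-\delta,N)$ space whose pointed Gromov--Hausdorff distance from $(\R^N,0)$ is at most $\delta$. Let $E$ be the set of $x\in B_1(o)$ such that
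\[
\sup_{y\in B_2(o)}|p_1(x',y)-p_1(x,y)|\ge\delta\,\dist(x,x')\qquad\forall x'\in B_\delta(x).
\]
Then $\meas(E)\ge\delta$.
\end{lemma}

\begin{proof}
The set $E$ is relatively closed in $B_1(o)$. Suppose that $(Y_j,o_j)$ is a counterexample for $\delta=1/j$, with corresponding set $E_j$. By Theorem~\ref{th:dpg}, $Y_j\to\R^N$ in the measured sense. Choose points $y_j^a\in Y_j$ converging to the standard basis vectors $e_a$, and put
\[
u_j:=\bigl(p_1(\cdot,y^a_j)\bigr)_{a=1}^N,\qquad G_j:=\bigl(\langle\nabla u_j^a,\nabla u_j^b\rangle\bigr)_{a,b}.
\]
By \eqref{eq:gauss}, the gradients and Laplacians of $u_j$ are uniformly bounded on balls of fixed radius around $o_j$. By Theorem~\ref{th:conv}, $G_j$ converges strongly in $L^2_{\rm loc}$ to the Gram matrix $G$ of the Gaussians $(4\pi)^{-N/2}e^{-|x-e_a|^2/4}$. This matrix is smooth, and $G(0)=\alpha I$ for some $\alpha=\alpha(N)>0$.

Thus for $0<s<1/2$ and large $j$ we have $\int_{B_{2s}(o_j)}|G_j-\alpha I|^2\di\meas\le C(N)s^{N+2}$, where $|\cdot|$ is the Hilbert--Schmidt norm. Fix $s=s(N)$ small enough. By the weak $L^1$ maximal inequality, for large $j$ at least half of the points $x\in B_s(o_j)$, in measure, satisfy
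\begin{equation}\label{eq:max}
\fint_{B_r(x)}|G_j-\alpha I|^2\di\meas\le\frac{\alpha^2}4\qquad\forall r\in(0,s].
\end{equation}
Since $\meas(E_j)<1/j$, one such point $x_j$ lies outside $E_j$. So there is $x_j'$ with
\begin{equation}\label{eq:degenerate}
0<r_j:=\dist(x_j,x_j')<1/j,\qquad|u_j(x_j')-u_j(x_j)|\le\sqrt N\,r_j/j .
\end{equation}

We now blow up at $x_j$. The measure of $B_1(x_j)$ tends to that of the Euclidean unit ball. By Bishop--Gromov and Theorem~\ref{th:dpg}, it follows that $(Y_j,r_j^{-1}\dist,x_j)\to(\R^N,0)$. On these spaces the maps $(u_j-u_j(x_j))/r_j$ have Gram matrix $G_j$. On each bounded set they have, for large $j$, Lipschitz constant at most $C(N)$ and Laplacian $O(r_j)$.

By Theorem~\ref{th:conv}, a subsequence converges to a Lipschitz harmonic map vanishing at $0$, that is, to a linear map $A:\R^N\to\R^N$. By \eqref{eq:max}, $|AA^T-\alpha I|\le\alpha/2$, so $A$ is invertible. But a subsequence of $x_j'$ converges to a unit vector, which $A$ annihilates by \eqref{eq:degenerate}. This is a contradiction.
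\end{proof}

\begin{proposition}\label{prop:good}
There is $c=c(N,v)\in(0,1)$ such that for every $(X,o)\in\cM(N,v)$ one can find $t\in[c,1]$ and a Borel set $E\subset B_1(o)$ with $\meas(E)\ge c$ and
\begin{equation}\label{eq:good}
\sup_{y\in B_1(o)}|p_t(x',y)-p_t(x,y)|\ge c\,\dist(x,x')\qquad\forall x\in E,\ x'\in B_c(x).
\end{equation}
\end{proposition}

\begin{proof}
We claim that there is $r_0=r_0(N,v)>0$ such that, for some $x_0\in B_{1/2}(o)$ and $r\in[r_0,1/4]$, the space $(X,r^{-1}\dist,x_0)$ satisfies the assumptions of Lemma~\ref{lem:blowup}. Otherwise take counterexamples with $r_0\to0$ and pass to a limit in $\cM(N,v)$. The limit has a point in $B_{1/2}(o)$ with tangent cone $\R^N$. At this point some small $r$ gives a space at distance less than $\delta/2$ from $\R^N$. The same $r$ then works for the approximating spaces, a contradiction.

The heat kernel at time $1$ of the rescaled space is $r^Np_{r^2}$. Hence Lemma~\ref{lem:blowup} gives the statement with $t=r^2$ and $c=\delta r_0^N$.
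\end{proof}

\subsection{An approximate logarithm}

Fix $(X,o)\in\cM(N,v)$ and let $t$ be given by Proposition~\ref{prop:good}. To an isometry $g$ we associate the bounded function
\[
L(g)(x,y):=p_t(gx,y)-p_t(x,y),\qquad x,y\in B_1(o),
\]
and we write $|L(g)|$ for its supremum norm.

\begin{proposition}\label{prop:log}
There are $\eps_1>0$ and $C_1\ge1$, depending only on $N$ and $v$, such that for all isometries with $\|g\|,\|h\|\le\eps_1$
\begin{gather}
C_1^{-1}\|g\|\le|L(g)|\le C_1\|g\|,\label{eq:log1}\\
|L(hg)-L(h)-L(g)|\le C_1\|g\|\|h\|.\label{eq:log2}
\end{gather}
\end{proposition}

\begin{proof}
Take $\eps_1=c/2$, with $c$ as in Proposition~\ref{prop:good}. For $\tau\in\{t/2,t\}$ and $x,x'\in B_2(o)$, the bound \eqref{eq:gauss} and Bishop--Gromov give
\[
|p_\tau(x,y)-p_\tau(x',y)|\le C(N,v)\,\dist(x,x')\,e^{-\dist(o,y)^2/10}\qquad\forall y\in X.
\]
This proves the upper bound in \eqref{eq:log1}. Since volumes grow at most exponentially, it also shows that $\Phi_{t/2}:B_2(o)\to L^2(X,\meas)$ is $C(N,v)$-Lipschitz.

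By invariance of the heat kernel, the value of $L(hg)-L(h)-L(g)$ at $(x,y)$ is
\[
p_t(gx,h^{-1}y)-p_t(x,h^{-1}y)-p_t(gx,y)+p_t(x,y).
\]
As $p_t(z,z')=\langle\Phi_{t/2}(z),\Phi_{t/2}(z')\rangle_{L^2}$, we obtain \eqref{eq:identity}. Then \eqref{eq:log2} follows from the Cauchy--Schwarz inequality.

For the lower bound, apply \eqref{eq:good} with $x'=gx$ and then Corollary~\ref{cor:disp}:
\[
|L(g)|\ge c\,\sup_{x\in E}\dist(gx,x)\ge\frac{c^2}{C(N)}\|g\|.\qedhere
\]
\end{proof}

From now on we set
\[
\eps=\eps(N,v):=\min\Bigl\{\frac{\eps_1}4,\frac1{32C_1^2}\Bigr\},\qquad C_0=C_0(N,v):=4C_1^2 .
\]

\begin{theorem}[Uniform Gleason inequalities]\label{th:gleason}
Let $(X,o)\in\cM(N,v)$ and let $g,h$ be isometries of $X$.
\begin{itemize}
\item[(1)] If $\|g\|,\|h\|\le\eps$, then $\|[g,h]\|\le C_0\|g\|\|h\|$.
\item[(2)] If $\|g^j\|\le\eps$ for $j=1,\dots,m$, then $m\|g\|\le C_0\|g^m\|$.
\end{itemize}
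\end{theorem}

\begin{proof}
(1) We have $\|hg\|\le2\eps$, $\|[g,h]\|\le4\eps$ and $gh=(hg)[g,h]$. By \eqref{eq:log2},
\[
|L(gh)-L(hg)|\le2C_1\|g\|\|h\|,\qquad|L(gh)-L(hg)-L([g,h])|\le2C_1\eps\|[g,h]\|.
\]
With \eqref{eq:log1} this gives $(C_1^{-1}-2C_1\eps)\|[g,h]\|\le2C_1\|g\|\|h\|$, which implies (1).

(2) Summing \eqref{eq:log2} for the pairs $(g^j,g)$, $1\le j<m$, we find
\begin{equation}\label{eq:powers}
|L(g^m)-mL(g)|\le C_1\eps\,m\|g\|.
\end{equation}
Hence $C_1\|g^m\|\ge(C_1^{-1}-C_1\eps)m\|g\|$, which implies (2).
\end{proof}

\begin{corollary}[No small almost subgroups]\label{cor:nsas}
There is $\eta=\eta(N,v)>0$ with the following property. Let $(X,o)\in\cM(N,v)$, and let $A$ be a set of isometries containing the identity and at least one other element. Suppose that for every $x\in B_1(o)$ the set $A^2x$ lies within distance $\eta\diam(Ax)$ of $Ax$. Then $\sup_{g\in A}\|g\|\ge\eps/2$.
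\end{corollary}

\begin{proof}
Fix an integer $m>2C_0$ and let $\eta=1/(2m)$. Suppose that $a:=\sup_A\|g\|<\eps/2$. By induction, $A^jx$ lies within distance $2(j-1)\eta a$ of $Ax$. So $\|g^j\|\le2a$ for $g\in A$ and $j\le m$. Theorem~\ref{th:gleason}(2) gives $ma\le2C_0a$, which is impossible since $a>0$.
\end{proof}

We shall also need a polynomial bound on the number of separated isometries. A set of isometries is \emph{$\delta$-separated} if $\|g^{-1}h\|>\delta$ for any two of its distinct elements.

\begin{lemma}\label{lem:count}
There is $b=b(N,v)$ with the following property. If $(X,o)\in\cM(N,v)$ is an $\RCD(0,N)$ space and $0<\delta\le1\le\Lambda$, then every $\delta$-separated subset of $\{g:\|g\|\le\Lambda\}$ has at most $(2\Lambda/\delta)^b$ elements.
\end{lemma}

\begin{proof}
By Bishop--Gromov, $B_1(o)$ has a $(\delta/4)$-dense subset $\{x_i\}$ with at most $C(N)\delta^{-N}$ points. Likewise $B_{\Lambda+1}(o)$ can be partitioned into $C(N)(\Lambda/\delta)^N$ sets of diameter at most $\delta/4$. If $gx_i$ and $hx_i$ lie in the same set for each $i$, then $\|g^{-1}h\|\le\delta$. This proves the lemma with an exponent that depends on $\delta$.

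It remains to prove that the left-invariant distance $\|g^{-1}h\|$ is doubling at scales $\rho\le\eps/2$, with a constant depending only on $N$ and $v$. The lemma then follows by using the first step with $\delta=\eps/2$ and halving the radius repeatedly.

Applying Proposition~\ref{prop:log} to $h=g(g^{-1}h)$ gives
\begin{equation}\label{eq:bilip}
(2C_1)^{-1}\|g^{-1}h\|\le|L(g)-L(h)|\le2C_1\|g^{-1}h\|\qquad\text{if }\|g\|,\|h\|\le\eps .
\end{equation}
Let $S$ be a $(\rho/2)$-separated subset of $\{\|g\|\le\rho\}$, and choose an integer $m$ with $\eps/2\le m\rho\le\eps$. For $g\in S$ and $j\le m$ we have $\|g^j\|\le\eps$. So \eqref{eq:powers} and \eqref{eq:bilip} give, for distinct $g,h\in S$,
\[
|L(g^m)-L(h^m)|\ge\frac{m\rho}{4C_1}-2C_1\eps^2\ge\frac{\eps}{16C_1}.
\]
By \eqref{eq:bilip} again, the $m$-th powers of the elements of $S$ are distinct and form an $\eps/(64C_1^2)$-separated subset of $\{\|g\|\le1\}$. The first step bounds their number in terms of $N$ and $v$.
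\end{proof}

\section{Virtual abelianness}\label{sec:groups}

Throughout this section $X$ is a noncollapsed $\RCD(0,N)$ space, $o\in X$, and
\[
V(x,r):=r^{-N}\meas(B_r(x)).
\]

\subsection{Excluding the Heisenberg group}

To allow volume growth slower than Euclidean, we pass to a smaller ball on which the volume ratio is bounded from below. The next lemma is a standard consequence of the dimension gap in Theorem~\ref{th:dpg}(3).

\begin{lemma}\label{lem:subball}
There are $v_0,\theta\in(0,1)$ and $a>0$, depending only on $N$, such that every ball $B_R(o)$ contains a ball $B_r(x_0)$ with
\[
V(x_0,r)\ge v_0,\qquad R\ge r\ge\theta R\,\min\{1,V(o,R)\}^a .
\]
\end{lemma}

\begin{proof}
We claim that for suitable $v_0$ and $\theta$, every ball $B_r(x)$ with $V(x,r)<v_0$ contains a ball $B_{r'}(x')$ with $\theta r\le r'\le r$ and $V(x',r')\ge2V(x,r)$.

Otherwise, after rescaling, there are spaces $(X_j,x_j)$ with $v_j:=V(x_j,1)\to0$ and $V(x',r')\le2v_j$ for all $x'\in B_{1/2}(x_j)$ and $r'\in[1/j,1/2]$. Along a subsequence, the spaces with the measures $\meas/v_j$ converge to some $(X_\infty,x_\infty,\nu)$. The measure $\nu$ is positive on $B_{1/2}(x_\infty)$, and $\nu(B_{r'}(x'))\le2(r')^N$ for all $x'$ in this ball and all $r'\le1/2$. Hence $\mathcal H^N(X_\infty)>0$, contrary to Theorem~\ref{th:dpg}(3).

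If $V(o,R)<v_0$, then at most $1+\log_2(1/V(o,R))$ applications of the claim produce a ball with volume ratio at least $v_0$. The lemma follows with $a=\log_2(1/\theta)$.
\end{proof}

Let $b=b(N,v_0)$ be the exponent of Lemma~\ref{lem:count}, and define $\beta=\beta(N)>0$ by
\begin{equation}\label{eq:beta}
b\,\bigl(2a(2N+1)+1\bigr)\,\beta=\tfrac12 .
\end{equation}

\begin{proposition}\label{prop:heis}
Assume that
\begin{equation}\label{eq:growth}
\limsup_{R\to\infty}\frac{\meas(B_R(o))}{R^{N-\beta}}>0 .
\end{equation}
Let $g,h$ belong to a discrete group of isometries of $X$, and suppose that $z=[g,h]$ commutes with $g$ and $h$. Then $z$ has finite order.
\end{proposition}

The idea is that at scale $R$ a suitable power of $z$ has about $R$ consecutive powers close to the identity. By Theorem~\ref{th:gleason}(2), it must then move points by much less than a unit distance.

\begin{proof}
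Suppose that $z$ has infinite order. By \eqref{eq:discrete} there is $\ell>0$ with
\begin{equation}\label{eq:ell}
\sup_{x\in B_1(o)}\dist(z^kx,x)\ge\ell\qquad\forall k\ge1 .
\end{equation}
Below, $C$ depends only on $N$. By \eqref{eq:growth} there are arbitrarily large $R$ with $V(o,R)\ge R^{-2\beta}$. For such $R$, let $B=B_r(x_0)$ be given by Lemma~\ref{lem:subball}, so that
\[
1\le\Lambda:=R/r\le CR^{2a\beta}.
\]
The space $(X,r^{-1}\dist,x_0)$ belongs to $\cM(N,v_0)$. We denote its displacement norm by
\[
\|f\|_B:=r^{-1}\sup_{x\in B}\dist(fx,x).
\]
In the space $(X,R^{-1}\dist)$ the set $B$ has measure at least $v_0\Lambda^{-N}$. Hence Corollary~\ref{cor:disp} gives, for every isometry $f$,
\begin{equation}\label{eq:transfer}
\sup_{x\in B_{2R}(o)}\dist(fx,x)\le C\Lambda^Nr\,\|f\|_B .
\end{equation}
Put
\[
D:=1+\dist(go,o)+\dist(ho,o),\qquad m:=\lfloor R/D\rfloor,\qquad\delta:=\Lambda^{-2N}R^{-\beta}.
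\]
For $0\le j\le m$, both $g^j$ and $h^j$ move $o$ by at most $R$. Therefore $\|g^j\|_B\le3\Lambda$ and $h^jB\subset B_{2R}(o)$.

By \eqref{eq:beta}, we have $(6\Lambda/\delta)^b\le CR^{1/2}<m$ for large $R$. So Lemma~\ref{lem:count}, applied to $1,g,\dots,g^m$, provides $1\le k\le m$ with $\|g^k\|_B\le\delta$. For $1\le j\le m$ we have
\[
(z^k)^j=[g^k,h^j]=g^{-k}\cdot h^{-j}g^kh^j .
\]
The displacement of $h^{-j}g^kh^j$ on $B$ equals that of $g^k$ on $h^jB$. By \eqref{eq:transfer},
\[
\|(z^k)^j\|_B\le C\Lambda^N\delta\qquad\forall j=1,\dots,m .
\]
The right hand side is at most $CR^{-\beta}$, which is less than $\eps(N,v_0)$ for large $R$. Theorem~\ref{th:gleason}(2) then yields $\|z^k\|_B\le C\Lambda^N\delta/m$. Using \eqref{eq:ell} and \eqref{eq:transfer}, we conclude that
\[
\ell\le C\Lambda^{2N}\delta\,\frac rm\le CD\,R^{-\beta}.
\]
This is false for large $R$.
\end{proof}

\begin{theorem}\label{th:gap}
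Let $X$ be a noncollapsed $\RCD(0,N)$ space satisfying \eqref{eq:growth} with $\beta=\beta(N)$. Then every finitely generated discrete group of isometries of $X$ is virtually abelian.

In particular, if $M^N$ is complete with $\Ric\ge0$ and its universal cover satisfies \eqref{eq:growth}, then every finitely generated subgroup of $\pi_1(M)$ is virtually abelian.
\end{theorem}

\begin{proof}
A discrete group of isometries of a proper space acts properly. So Milnor's packing argument \cite{Mi} shows that the group has polynomial growth. By Gromov's theorem \cite{Gr}, it has a nilpotent subgroup $\Gamma'$ of finite index. Since $\Gamma'$ is finitely generated, we may take it torsion free.

If $\Gamma'$ were not abelian, we could choose $g$ in its second center but not in its center, and $h\in\Gamma'$ not commuting with $g$. Then $[g,h]$ would be central of infinite order, contrary to Proposition~\ref{prop:heis}. The last assertion follows by considering deck transformations.
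\end{proof}

\subsection{Euclidean volume growth and the bound on the index}

The remaining argument follows the classical proofs of the theorems of Jordan, Bieberbach and Zassenhaus, with Theorem~\ref{th:gleason} in place of matrix estimates.

\begin{theorem}\label{th:main}
Let $X$ be a noncollapsed $\RCD(0,N)$ space with $\lim_{R\to\infty}V(o,R)\ge v>0$. Then every discrete group $\Gamma$ of isometries of $X$ has a normal abelian subgroup of index at most $C(N,v)$.

In particular, if $M^N$ is complete with $\Ric\ge0$ and its universal cover satisfies \eqref{eq:evg}, then $\pi_1(M)$ has a normal abelian subgroup of index at most $C(N,v)$.
\end{theorem}

\begin{proof}
By Bishop--Gromov, $(X,R^{-1}\dist,o)\in\cM(N,v)$ for all $R>0$. Its displacement norm is
\[
\|g\|_R:=R^{-1}\sup_{x\in B_R(o)}\dist(gx,x)\le2+R^{-1}\dist(go,o).
\]
Fix a nonprincipal ultrafilter $\omega$ on the positive integers, and put $\|g\|_\infty:=\lim_{R\to\omega}\|g\|_R\in[0,2]$. This function is symmetric and subadditive. It is also invariant under conjugation. Indeed, $x\mapsto\dist(gx,x)$ is $2$-Lipschitz, so
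\[
\|h^{-1}gh\|_R\le\|g\|_R+2R^{-1}\dist(ho,o).
\]
Let $\eps$ and $C_0$ be the constants of Theorem~\ref{th:gleason}, and let $\eps':=\eps/3$. Note that $C_0\eps'\le1/2$. Define
\[
A:=\langle g\in\Gamma:\ \|g\|_\infty<\eps'\rangle ,
\]
which is a normal subgroup of $\Gamma$.

\textit{Step 1: the index of $A$ is bounded.} If $g_1,\dots,g_k$ lie in different cosets of $A$, then $\|g_i^{-1}g_j\|_\infty\ge\eps'$ for $i\ne j$. So for some $R$ these elements satisfy $\|g_i\|_R\le3$ and are $(\eps'/2)$-separated for $\|\cdot\|_R$. Lemma~\ref{lem:count} gives $k\le(12/\eps')^{b(N,v)}$.

\textit{Step 2: $A$ is abelian.} Let $g,h\in\Gamma$ satisfy $\|g\|_\infty,\|h\|_\infty<\eps'$. Call $g$ and $h$ commutators of weight $1$. Call $[f,s]$ a commutator of weight $k+1$ if $f$ has weight $k$ and $s\in\{g,h\}$.

For $\omega$-almost every $R$ we have $\|g\|_R,\|h\|_R<\eps'$. For such $R$, Theorem~\ref{th:gleason}(1) shows by induction that every commutator $f$ of weight $k$ satisfies
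\[
\|f\|_R\le2^{1-k}\eps' .
\]
In particular $\|f\|_\infty\le\eps'$. Applying \eqref{eq:discrete} at one such scale $R$, we see that all commutators of large weight are trivial.

Suppose that $[g,h]\ne1$. Let $z=[f,s]$ be a nontrivial commutator of maximal weight, which is at least $2$. Then $z$ commutes with $g$ and $h$, and hence with $f$ and $s$. Condition \eqref{eq:growth} holds, so Proposition~\ref{prop:heis} shows that $z$ has finite order $m$. For every $j$,
\[
\|z^j\|_\infty=\|f^{-1}\cdot s^{-j}fs^j\|_\infty\le2\|f\|_\infty<\eps .
\]
Thus there is $R$ with $\|z^j\|_R\le\eps$ for $j=1,\dots,m$. Theorem~\ref{th:gleason}(2) gives
\[
m\|z\|_R\le C_0\|z^m\|_R=0 .
\]
So $z=1$, a contradiction. Hence the generators of $A$ commute with each other, and $A$ is abelian.
\end{proof}

\begin{remark}
Wei's examples \cite{Wei} show that Theorems~\ref{th:gap} and \ref{th:main} fail without a hypothesis on volume growth. Our exponent $\beta(N)$ comes from compactness arguments, and we do not know its optimal value.

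The lower volume bound is also needed in Theorem~\ref{th:gleason}(2). On the product of $\R^{N-1}$ with a short circle, the half turn of the circle has order two and arbitrarily small displacement.
\end{remark}

\end{document}
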